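\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}[1]{\mathsf{#1}}
\newcommand{\mS}{\mathcal S}
\newcommand{\mC}{\mathcal C}
\newcommand{\mX}{\mathcal X}
\newcommand{\TC}{\mathfrak S_1}
\newcommand{\rin}{\rho_{\mathrm{in}}}
\newcommand{\fin}{f_{\mathrm{in}}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\newcommand{\step}[2]{\medskip\noindent\textbf{\# Step #1: #2.}\smallskip\par\noindent}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Hu}{Hu}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

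\title{Exponential decay to equilibrium for the quantum Fokker-Planck equation, uniformly in Planck's constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the quantum Fokker-Planck (Caldeira-Leggett) equation has a unique steady state, which attracts solutions exponentially fast in a weighted trace norm. The class of potentials contains all polynomials with positive definite leading part, and the limiting case of the Lindblad condition is allowed. The rate does not depend on Planck's constant. This extends (Arnold et al., 2012), where the potential is a small perturbation of the harmonic one. Since the steady state is not explicit, we add a Lyapunov weight to the norm, as in (Bouin et al., 2017), so that solutions of equal mass contract, and obtain the steady state as a fixed point. We deduce that the classical limit holds in trace norm uniformly in time, with an error of sharp order $\hbar^2$ for smooth data.
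\end{abstract}

\noindent{\bf AMS Class. No:} 35B40, 35Q40, 35Q84, 81S22, 81S30

\section{Introduction}

The quantum Fokker-Planck equation is the standard Markovian model for a quantum particle in contact with a heat bath. It goes back to Caldeira and Leggett \cite{CL}, and versions that preserve positivity are due to Lindblad \cite{Lindblad} and Di\'osi \cite{Diosi}, among others. It is used in quantum optics, in the theory of decoherence and in semiconductor modelling. The long time behaviour of its classical counterpart is well understood for general confining potentials \cite{MSH,HN,Villani,DMS}. Much less is known in the quantum case, where the Gibbs state is not stationary and no formula for the steady state is available unless the potential is quadratic.

The unknown is a density operator $\rho(t)$ on $\mathfrak h=L^2(\RR^d)$, $d\ge1$. With $p=-i\hbar\nabla$, the Hamiltonian $H=\frac12|p|^2+V(x)$ and a friction $\gamma>0$, the equation reads
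\begin{equation}\label{qfp}
\begin{aligned}
\partial_t\rho=\op L_\hbar\rho:={}&-\frac i\hbar[H,\rho]-\frac{i\gamma}{2\hbar}\sum_{j=1}^d[x_j,p_j\rho+\rho p_j]\\
&-\frac1{\hbar^2}\sum_{j=1}^d\Big(D_{pp}[x_j,[x_j,\rho]]-2D_{pq}[x_j,[p_j,\rho]]+D_{qq}[p_j,[p_j,\rho]]\Big).
\end{aligned}
\end{equation}
The Wigner function $f(x,\xi)=(2\pi)^{-d}\int\rho(x+\frac{\hbar y}2,x-\frac{\hbar y}2)e^{-i\xi\cdot y}\,\rd y$ then solves the Wigner-Fokker-Planck equation
\begin{equation}\label{wfp}
\partial_tf+\xi\cdot\nabla_xf+\Theta_\hbar f=\gamma\dv_\xi(\xi f)+D_{pp}\Delta_\xi f+2D_{pq}\nabla_x\cdot\nabla_\xi f+D_{qq}\Delta_xf,
\end{equation}
where $\Theta_\hbar$ acts in the variables $(x,y)$ as multiplication by $\frac i\hbar\big(V(x+\frac{\hbar y}2)-V(x-\frac{\hbar y}2)\big)$. Its classical limit at temperature $T>0$ is the kinetic Fokker-Planck equation
\begin{equation}\label{kfp}
\partial_tf=\op L_0f:=-\xi\cdot\nabla_xf+\dv_\xi\big((\nabla V+\gamma\xi)f\big)+\gamma T\Delta_\xi f,
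\end{equation}
whose equilibrium is the probability density $f_\infty$ proportional to $\exp(-(\frac12|\xi|^2+V)/T)$. We work under the following assumptions:
\begin{itemize}
\item[] \textbf{(H1)} \textit{Regularity}: $V\in C^\infty(\RR^d)$, $V\ge0$, and each derivative of $V$ grows at most polynomially.
\item[] \textbf{(H2)} \textit{Confinement}: $x\cdot\nabla V\ge c_0(V+|x|^2)-C_0$ for some $c_0,C_0>0$.
\item[] \textbf{(H3)} \textit{Behaviour at infinity}: $|\nabla V|\le C_0(1+V)$ and $\limsup_{|x|\to\infty}\Delta V/V\le0$.
\item[] \textbf{(H4)} \textit{Lindblad condition and scaling}: $0<\hbar\le1$, $D_{qq}>0$, and for some $K>0$,
$$
D_{pp}D_{qq}-D_{pq}^2\ge\frac{\hbar^2\gamma^2}{16},\qquad |D_{pp}-\gamma T|+|D_{pq}|+D_{qq}\le K\hbar^2 .
$$
\end{itemize}
A constant is called \emph{uniform} if it depends only on $d,V,\gamma,T,K$. Constants are uniform unless we say otherwise.

\begin{remark}
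Up to an additive constant, \textbf{(H1-2-3)} hold for every polynomial of even degree whose leading homogeneous part is positive away from the origin, such as the double well $(|x|^2-1)^2$. They also hold for $|x|^2/2+U$ when all derivatives of $U$ of positive order are bounded, however large. Note that \textbf{(H2)} implies $V\ge c|x|^2-C$.

The first inequality in \textbf{(H4)} is the usual condition for complete positivity. The second one only serves to compare different values of $\hbar$: any single equation satisfies it for suitable $T$ and $K$. The usual minimal completion of the Caldeira-Leggett equation, $D_{pp}=\gamma T$, $D_{pq}=0$, $D_{qq}=\gamma\hbar^2/(16T)$, is an equality case of the first inequality.
\end{remark}

\begin{remark}
For the harmonic potential, exponential convergence was proved by Sparber et al.\ \cite{SCDM}. Arnold, Fagnola and Neumann \cite{AFN} added a large but sub-quadratic perturbation, and obtained a steady state and convergence without a rate. The closest earlier result is that of Arnold, Gamba, Gualdani, Mischler, Mouhot and Sparber \cite{AGGMMS}, who proved exponential convergence for small smooth perturbations of the harmonic potential. We know of no rate outside this perturbative regime, in particular none for the double well, and of no rate that is uniform in $\hbar$ for a non-quadratic potential.

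The classical limit of Lindblad equations was studied by Hern\'andez, Ranard and Riedel \cite{HRR} and by Galkowski and Zworski \cite{GZ}. They treat general jump operators and weak noise, for Hamiltonians of at most quadratic growth. Their error bounds grow with time, and are useful up to a negative power of $\hbar$. We keep the noise fixed and cover all times.
\end{remark}

We now fix the functional framework. Let $\TC$ be the space of self-adjoint trace class operators on $\mathfrak h$, with norm $\|\cdot\|_1$, and let $\mC\subset\TC$ consist of those with kernel in the Schwartz space $\mS$. A \emph{state} is a non-negative operator of trace one. We write $\Op$ for the Weyl quantisation and $\varrho[f]=(2\pi\hbar)^d\Op(f)$ for the operator with Wigner function $f$. Set $N=1+|x|^2+|p|^2$, and let $W$ be the Friedrichs extension from $\mS$ of
$$
W=1+V(x)+\tfrac14|p|^2+\tfrac14|p+\gamma x|^2 .
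$$
This is the weight of our norm. We call $\tr W\rho\in[0,\infty]$ the \emph{energy} of $\rho\ge0$.

\begin{proposition}\label{weight}
Assume \textbf{(H1-2-3-4)}. There are uniform constants $a,b,c,C>0$ such that, as quadratic forms on $\mS$,
$$
c\,(N+V)\le W\le C(N+V),\qquad \op L_\hbar^*W\le-aW+b .
$$
\end{proposition}

In Section~\ref{sec:weight} we show that \eqref{qfp} generates a unique semigroup $(S_t)_{t\ge0}$ of contractions on $\TC$. It preserves positivity and the trace, and
\begin{equation}\label{drift}
\tr WS_t\rho\le e^{-at}\tr W\rho+\frac ba\tr\rho\qquad(\rho\ge0).
\end{equation}
We study it on the Banach space
$$
\mX:=W^{-1/2}\,\TC\,W^{-1/2},\qquad \|\omega\|_W:=\|W^{1/2}\omega W^{1/2}\|_1\ge\|\omega\|_1 ,
$$
which is spanned by the states of finite energy. Our main result is the following.

\begin{theorem}\label{main}
Let \textbf{(H1-2-3-4)} hold. Then \eqref{qfp} has exactly one stationary state $\rho_\infty$. Its energy is at most $b/a$, and $S_t\rho\to\rho_\infty$ in trace norm for every state $\rho$. For all $\omega\in\mX$ and $t\ge0$,
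\begin{equation}\label{decay}
\|S_t\omega-(\tr\omega)\rho_\infty\|_W\le Ce^{-\lambda t}\,\|\omega-(\tr\omega)\rho_\infty\|_W ,
\end{equation}
where $C$ and $\lambda>0$ depend only on $d,V,\gamma,T,K$, and not on $\hbar$.
\end{theorem}

The uniformity in $\hbar$ makes the classical limit valid for all times. Let $P_t$ be the semigroup of \eqref{kfp} on probability measures, defined by the Langevin process. Let $|z\rangle$ be the standard coherent state centred at $z\in\RR^{2d}$, and define the Husimi function and the anti-Wick quantisation by
$$
\Hu\rho\,(z)=(2\pi\hbar)^{-d}\langle z|\rho|z\rangle,\qquad \op Q\mu=\int\proj z\,\mu(\rd z).
$$

\begin{theorem}\label{classical}
Let \textbf{(H1-2-3-4)} hold.
\begin{enumerate}
\item[(i)] For every probability density $\fin\in\mS(\RR^{2d})$ there is $C'$, independent of $\hbar$, such that for all states $\rin\in\mX$ and all $t\ge0$,
$$
\|S_t\rin-\varrho[P_t\fin]\|_W\le Ce^{-\lambda t}\|\rin-\varrho[\fin]\|_W+C'\hbar^2 .
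$$
\item[(ii)] The order $\hbar^2$ is attained by the steady state: $c\hbar^2\le\|\rho_\infty-\varrho[f_\infty]\|_W\le C\hbar^2$.
\item[(iii)] Let $\rin^\hbar$ be states of bounded energy such that $\Hu\rin^\hbar\to\mu$ weakly as $\hbar\to0$. Then, for every $t_0>0$, $\sup_{t\ge t_0}\|S_t\rin^\hbar-\op QP_t\mu\|_1\to0$.
\end{enumerate}
\end{theorem}

A similar strategy appears in the work of Bouin, Hoffmann and Mouhot \cite{BHM} on fibre lay-down. They add to the norm a small multiple of a Lyapunov weight, and prove an estimate that does not refer to the unknown steady state. Applied to two solutions of equal mass it is a contraction, from which existence, uniqueness and decay all follow. Here the weight is an operator, and $\hbar=0$ plays the part of their belt at rest. They rely on $L^2$ hypocoercivity, whereas the norm adapted to arbitrary states is the trace norm. We use instead the fact that any two solutions overlap, as in Harris' theorem \cite{HM}. The main work is to prove this overlap without a maximum principle for $f$, for all initial states, and uniformly as $\hbar\to0$, when the diffusion degenerates.

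Section~\ref{sec:contr} derives the contraction estimate from the weight and the overlap. Section~\ref{sec:weight} deals with the weight and the semigroup, and Section~\ref{sec:overlap} with the overlap. The two theorems are proved in Section~\ref{sec:steady}.

\section{Contraction estimate}\label{sec:contr}

For a small parameter $\zeta\in(0,1)$, let $W_\zeta=1+\zeta W$ and
$$
\op G[\omega]:=\|W_\zeta^{1/2}\omega W_\zeta^{1/2}\|_1,\qquad\omega\in\mX .
$$
We have
\begin{equation}\label{minform}
\op G[\omega]=\min\big\{\tr W_\zeta(\rho+\sigma):\ \omega=\rho-\sigma,\ \rho,\sigma\ge0\big\}.
\end{equation}
Indeed, one inequality is the triangle inequality, and equality is reached by splitting $W_\zeta^{1/2}\omega W_\zeta^{1/2}$ into its positive and negative parts. The same formula holds for $\|\cdot\|_W$, so that
\begin{equation}\label{equiv}
\zeta\|\omega\|_W\le\op G[\omega]\le(1+\zeta)\|\omega\|_W .
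\end{equation}

\begin{proposition}\label{contr}
Assume \textbf{(H1-2-3-4)}. There are uniform constants $\zeta,\theta\in(0,1)$ and $C$ such that
$$
\op G[S_1\omega]\le\theta\,\op G[\omega]+C\,|\tr\omega|\qquad\text{for all }\omega\in\mX .
$$
\end{proposition}

The proof uses \eqref{drift} and the next statement, which is proved in Section~\ref{sec:overlap}.

\begin{proposition}\label{overlap}
Assume \textbf{(H1-2-3-4)}. For every $E>0$ there is $\delta>0$, depending only on $E,d,V,\gamma,T,K$, such that $\|S_1\rho-S_1\sigma\|_1\le2-\delta$ for all states $\rho,\sigma$ of energy at most $E$.
\end{proposition}

\subsection{Proof of Proposition \ref{contr}}

We adapt the argument of Hairer and Mattingly \cite{HM}. Step 2 requires a change, because the energy of $|\rho-\sigma|$ is not controlled by the energies of $\rho$ and $\sigma$.

First let $\tr\omega=0$ and $\omega\ne0$, and take an optimal pair $\rho,\sigma$ in \eqref{minform}. They have equal traces, so by homogeneity we may assume that they are states. Then $\op G[\omega]=2+\zeta E$ with $E=\tr W(\rho+\sigma)$. Put $\theta_0=(1+e^{-a})/2$ and $E_0=4b/(a(1-e^{-a}))$.

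\step1{Large energy}
If $E\ge E_0$, then \eqref{drift} gives $\tr W(S_1\rho+S_1\sigma)\le e^{-a}E+2b/a\le\theta_0E$. By \eqref{minform},
$$
\op G[S_1\omega]\le2+\zeta\theta_0E\le\frac{2+\zeta\theta_0E_0}{2+\zeta E_0}\,\op G[\omega].
$$

\step2{Bounded energy}
If $E\le E_0$, the states $S_1\rho$ and $S_1\sigma$ have energy at most $E_1=E_0+b/a$. Write $W_\zeta^{1/2}=1+Y$, so that $Y\ge0$ and $Y^2\le\zeta W$. For a state $\rho'$ of energy at most $E_1$, the Cauchy-Schwarz inequality for the Hilbert-Schmidt norm $\|\cdot\|_2$ gives
$$
\|(1+Y)\rho'(1+Y)-\rho'\|_1\le2\|Y\rho'^{1/2}\|_2+\|Y\rho'^{1/2}\|_2^2\le2\sqrt{\zeta E_1}+\zeta E_1 .
$$
Let $\delta$ be given by Proposition~\ref{overlap} for the energy $E_0$, and fix $\zeta$ so small that the right-hand side is at most $\delta/4$. Then
$$
\op G[S_1\omega]\le\|S_1\rho-S_1\sigma\|_1+\delta/2\le2-\delta/2\le(1-\delta/4)\,\op G[\omega].
$$

\step3{Putting the two steps together}
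Let $\theta$ be the larger of the two factors above. This settles the case $\tr\omega=0$. In general, apply this case to $\omega-(\tr\omega)\proj0$. The coherent state $\proj0$ has uniformly bounded energy by \textbf{(H1)}, and so has its image under $S_1$ by \eqref{drift}. \qed

\section{The weight $W$ and the semigroup}\label{sec:weight}

\subsection{Proof of Proposition \ref{weight}}

The comparison with $N+V$ follows from $\gamma^2|x|^2\le2|p|^2+2|p+\gamma x|^2$. The Weyl symbol of $W$ is
$$
w=1+V+\tfrac12|\xi|^2+\tfrac\gamma2x\cdot\xi+\tfrac{\gamma^2}4|x|^2,
$$
the usual Lyapunov function of the Langevin process \cite{MSH}. Since $w$ has degree two in $\xi$, the identity $\frac i\hbar[V,W]=-\Op(\nabla V\cdot\nabla_\xi w)$ is exact. The other terms of \eqref{wfp} are differential operators. Moreover,
$$
\xi\cdot\nabla_xw-(\nabla V+\gamma\xi)\cdot\nabla_\xi w=-\tfrac\gamma2\big(|\xi|^2+x\cdot\nabla V\big).
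$$
Therefore
$$
\op L_\hbar^*W=-\tfrac\gamma2|p|^2-\tfrac\gamma2\,x\cdot\nabla V+D_{qq}\Delta V+d\big(D_{pp}+\gamma D_{pq}+\tfrac{\gamma^2}2D_{qq}\big).
$$
The diffusion coefficients are uniformly bounded by \textbf{(H4)}, and $\Delta V\le\eps V+C_\eps$ for every $\eps>0$ by \textbf{(H3)}. We conclude with \textbf{(H2)}. \qed

\subsection{Existence of a $\mC_0$-semigroup}

\begin{theorem}\label{semigroup}
There is exactly one $\mC_0$-semigroup $(S_t)$ of contractions on $\TC$ whose generator agrees with $\op L_\hbar$ on $\mC$. It preserves positivity and the trace, and satisfies \eqref{drift}. Moreover:
\begin{enumerate}
\item[(a)] Let $Y=\Op(\varphi)$, where $\varphi\in\mS(\RR^{2d})$ or $\varphi=\varphi(x)\in C_c^\infty(\RR^d)$. For every state $\rho\in\mX$,
$$
\tr YS_t\rho-\tr Y\rho=\int_0^t\tr\big((\op L_\hbar^*Y)S_s\rho\big)\,\rd s .
$$
\item[(b)] For fixed $t$ and $\rho\in\TC$, the operator $S_t\rho$ depends continuously in trace norm on the parameters $(\hbar,D_{pp},D_{pq},D_{qq})$ allowed by \textbf{(H4)}.
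\end{enumerate}
\end{theorem}

\begin{proof}
The use of a weight to prove conservation of the trace is in the spirit of \cite{CF}. In this proof $c$ and $C$ may depend on $\hbar$.

\step1{Lindblad form}
Set
$$
\nu=\sqrt{2D_{qq}},\qquad\alpha=\frac1\nu\Big(\frac\gamma2-\frac{2iD_{pq}}\hbar\Big),\qquad\alpha'=\Big(\frac{2D_{pp}}{\hbar^2}-|\alpha|^2\Big)^{1/2}.
$$
Then $\re\alpha>0$, and $\alpha'$ is real by \textbf{(H4)}. For $1\le j\le d$ let $A_j=\alpha x_j+\nu\partial_j$ and $A_{d+j}=\alpha'x_j$. Expanding the commutators, we find $\op L_\hbar\rho=B\rho+\rho B^*+\op J\rho$ on $\mC$, where
$$
\op J\rho=\sum_{k=1}^{2d}A_k\rho A_k^*,\qquad B=-\frac i\hbar\Big(H+\frac\gamma4(x\cdot p+p\cdot x)\Big)-\frac12\sum_{k=1}^{2d}A_k^*A_k .
$$

\step2{The operator $B$}
The operator $B$ is the sum of $\frac12(\nu^2+i\hbar)\Delta$, a multiple of $x\cdot\nabla$ and a multiplication operator. The symbol $|\alpha x_j+i\nu\xi_j/\hbar|^2$ is a positive definite quadratic form in $(x_j,\xi_j)$. Hence, on $C_c^\infty$,
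\begin{equation}\label{diss}
-2\re\jp{u,Bu}=\sum_k\|A_ku\|^2\ge c\big(\|xu\|^2+\|\nabla u\|^2\big)-C\|u\|^2 .
\end{equation}
Let $u\in H^2_{\rm loc}$, and let $\chi$ be real, Lipschitz and compactly supported. The values of the sesquilinear form of $B$ at $(\chi^2u,u)$ and at $(\chi u,\chi u)$ differ by at most
$C\|u\nabla\chi\|\,(\|\nabla(\chi u)\|+\|x\chi u\|+\|u\nabla\chi\|)$. Thus
\begin{equation}\label{cacc}
2\re\jp{\chi^2u,Bu}\le-c\|x\chi u\|^2+C\|\chi u\|^2+C\|u\nabla\chi\|^2 .
\end{equation}
The same holds for the formal adjoint of $B$. Taking $\chi=\chi_0(\cdot/R)$ with a standard cut-off $\chi_0$ and letting $R\to\infty$, we see that this adjoint has no $L^2$ eigenfunction with a large positive eigenvalue. By the Lumer-Phillips theorem, the closure of $B$ on $C_c^\infty$ generates a contraction semigroup. We still denote it by $B$. The operators $A_k$ and the relations \eqref{diss} extend to its domain $D(B)$.

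Next take $\chi=\jp x^m\chi_0(\cdot/R)$ in \eqref{cacc}. If $u\in D(B)$ and $\jp x^mu,\jp x^mBu\in L^2$, we get $\jp x^{m+1}u\in L^2$. By induction, all $u\in\bigcap_nD(B^n)$ satisfy $\jp x^mu\in L^2$ for all $m$. By \textbf{(H1)}, the interior elliptic estimates for $B$ on the unit ball around $x$ have constants that grow polynomially in $x$. Hence $\bigcap_nD(B^n)=\mS$, and the two Fr\'echet topologies agree by the open mapping theorem. So $e^{tB}$ is a differentiable semigroup on $\mS$.

\step3{Construction and approximation}
We use a theorem of Davies \cite{Davies}. Suppose that $B$ generates a contraction semigroup and that the equality in \eqref{diss} holds on $D(B)$. Then there is a $\mC_0$-semigroup $S_t$ of positive contractions on $\TC$ whose generator is defined on $\proj u$ for all $u\in D(B)$, and maps it to
$$
|Bu\rangle\langle u|+|u\rangle\langle Bu|+\sum_k\proj{A_ku}.
$$
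The generator is closed, so Hermite expansions show that it agrees with $\op L_\hbar$ on $\mC$.

Let $\rho=\proj u$ with $u\in\mS$ and $\|u\|=1$. Define non-negative $C^1$ curves in $\mC$ by
$$
\rho_0(t)=e^{tB}\rho\,e^{tB^*},\qquad\rho_n(t)=\int_0^te^{(t-s)B}\,\op J\rho_{n-1}(s)\,e^{(t-s)B^*}\rd s,\qquad\rho^{(n)}=\rho_0+\dots+\rho_n .
$$
They satisfy
\begin{equation}\label{approx}
\partial_t\rho^{(n)}=\op L_\hbar\rho^{(n)}-\op J\rho_n,\qquad\op J\rho_n\ge0 .
\end{equation}
Taking the trace gives $\tr\rho^{(n)}(t)=1-\eps_n(t)$, where $\eps_n(t)=\int_0^t\|\op J\rho_n\|_1\,\rd s$. Testing against $W$ and using Proposition~\ref{weight} gives $\tr W\rho^{(n)}(t)\le e^{-at}\tr W\rho+b/a$. Since $\sum_kA_k^*A_k\le CW$, the series $\sum_n\eps_n(t)$ converges. So $\eps_n(t)\to0$.

Duhamel's formula and \eqref{approx} now give $\|S_t\rho-\rho^{(n)}(t)\|_1\le\eps_n(t)$, and this holds for any semigroup as in the statement. Uniqueness and conservation of the trace follow by density. The energy is lower semicontinuous in trace norm, and $\mS$ is a form core for $W$. Hence \eqref{drift} holds for $\rho$, and then for all non-negative operators.

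For (a), test \eqref{approx} against the bounded operator $Y$. The operator $W^{-1/2}(\op L_\hbar^*Y)W^{-1/2}$ is compact, because $(\op L_\hbar^*Y)W^{-1/2}$ is bounded and $W^{-1/2}$ is compact. So $\sigma\mapsto\tr((\op L_\hbar^*Y)\sigma)$ is continuous in trace norm on sets of non-negative operators of bounded energy. We may therefore let $n\to\infty$, and then approximate a general state in $\mX$.

For (b), let $\op L'$ and $S_t'$ correspond to other parameters. By \eqref{approx},
$$
\|S_t'\rho-S_t\rho\|_1\le2\eps_n(t)+\int_0^t\|(\op L'-\op L_\hbar)\rho^{(n)}(s)\|_1\,\rd s .
$$
For fixed $n$ the integral tends to zero as the parameters converge. We conclude by letting $n\to\infty$ and by density.
\end{proof}

\section{Overlap of two solutions}\label{sec:overlap}

\subsection{Fixed $\hbar$}

\begin{lemma}\label{fixed}
For any two states $\rho$ and $\sigma$, we have $\|S_1\rho-S_1\sigma\|_1<2$.
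\end{lemma}

\begin{proof}
Two states are at distance $2$ exactly when their supports (the closures of their ranges) are orthogonal. We show that the supports of solutions contain too many vectors for this to happen. The link between supports and controlled Schr\"odinger equations is known, see \cite{FM}. Constants may depend on $\hbar$, and we write $z\cdot A=\sum_{j\le d}z_jA_j$ for $z\in\RR^d$.

\step1{Controlled trajectories}
By \eqref{diss}, $z\cdot A$ has relative bound zero with respect to $B$, and $B+z\cdot A-|z|^2/2$ is dissipative. So $B+z\cdot A$ generates a semigroup. For $u\in D(B)$, let $u(s)=e^{s(B+z\cdot A)}u$ and $\omega(s)=e^{-|z|^2s}\proj{u(s)}$. Then
$$
\op L_\hbar\omega-\partial_s\omega=\sum_{j\le d}(A_j-z_j)\,\omega\,(A_j-z_j)^*+\sum_{k>d}A_k\omega A_k^*\ge0 .
$$
By Duhamel's formula and positivity,
\begin{equation}\label{dom}
e^{-|z|^2s}\proj{u(s)}\le S_s\proj u .
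\end{equation}
This extends to all $u\in\mathfrak h$ by density.

\step2{Exponential decay in space}
Let $\phi$ be real, bounded and Lipschitz. From \eqref{cacc} and an integration by parts we get, for $u\in D(B)$,
\begin{align}
2\re\jp{e^{2\phi}u,Bu}&\le\int\big(-c|x|^2+C+C\|\nabla\phi\|_\infty^2\big)\,e^{2\phi}|u|^2,\label{w1}\\
2\re\jp{e^{2\phi}u,z\cdot Au}&=\int\big(2\re\alpha\;z\cdot x-2\nu\,z\cdot\nabla\phi\big)\,e^{2\phi}|u|^2.\label{w2}
\end{align}
Take $\phi=Mt\min(\jp x,R)$ and $u_t=e^{tB}u$. For $t\le1$, \eqref{w1} gives $\frac{\rd}{\rd t}\|e^\phi u_t\|^2\le C_M\|e^\phi u_t\|^2$, with $C_M$ independent of $R$. Letting $R\to\infty$ and using density,
\begin{equation}\label{expdec}
e^{M\jp x}u_t\in L^2\qquad\text{for all }u\in\mathfrak h,\ t\in(0,1],\ M>0 .
\end{equation}

\step3{Impulsive controls}
The flow of the first order operator $z\cdot A$ is explicit:
$$
(e^{z\cdot A}u)(x)=e^{\alpha z\cdot x+\alpha\nu|z|^2/2}\,u(x+\nu z).
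$$
Let $M=|z|\re\alpha$. We claim that
\begin{equation}\label{impulse}
e^{\eps B+z\cdot A}u\to e^{z\cdot A}u\ \text{ in }L^2\text{ as }\eps\to0^+,\quad\text{whenever }e^{M\jp x}u\in L^2 .
\end{equation}
For $r\in[0,1]$, let $y(r)=e^{r(\eps B+z\cdot A)}u$ and $\phi=M(1-r)\min(\jp x,R)$, where $R\ge2M/(c\eps)$ and $\eps\le1$. By \eqref{w1} and \eqref{w2},
$$
\frac{\rd}{\rd r}\|e^\phi y\|^2\le\int\big(2M|x|-2M\min(\jp x,R)-c\eps|x|^2+C_z\big)e^{2\phi}|y|^2\le C_z\|e^\phi y\|^2 .
$$
Hence $\|y(r)\|\le C_z\|e^{M\jp x}u\|$, uniformly in $\eps$. The operator $e^{z\cdot A}$ obeys the same bound, so it suffices to prove \eqref{impulse} for $u\in C_c^\infty$. In that case
$$
e^{\eps B+z\cdot A}u-e^{z\cdot A}u=\eps\int_0^1e^{(1-r)(\eps B+z\cdot A)}B\,e^{rz\cdot A}u\,\rd r=O(\eps),
$$
because the functions $Be^{rz\cdot A}u$ are bounded and supported in a fixed compact set.

\step4{Conclusion}
Suppose that $\|S_1\rho-S_1\sigma\|_1=2$. Since $S_t$ is a contraction, $S_t\rho$ and $S_t\sigma$ have orthogonal supports for all $t\in[0,1]$. Take eigenvectors $u$ of $\rho$ and $v$ of $\sigma$ with positive eigenvalues. Fix $t\in(0,1/2)$ so small that $u_t=e^{tB}u$ and $v_t=e^{tB}v$ are non-zero.

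Apply \eqref{dom} with the control $0$ during the time $t$, and then with the control $z/\eps$ during the time $\eps\le1/2$. We find that $e^{\eps B+z\cdot A}u_t$ lies in the support of $S_{t+\eps}\rho$. Likewise, $e^{\eps B+z'\cdot A}v_t$ lies in the support of $S_{t+\eps}\sigma$. By \eqref{expdec} and \eqref{impulse}, $\jp{e^{z\cdot A}u_t,e^{z'\cdot A}v_t}=0$ for all $z,z'\in\RR^d$. With $z'=z+h$, this reads
$$
\int e^{2\re\alpha\,z\cdot y}\;e^{\alpha h\cdot y}\,\overline{u_t(y)}\,v_t(y+\nu h)\,\rd y=0\qquad\text{for all }z,h\in\RR^d .
$$
By \eqref{expdec} and the injectivity of the Laplace transform in $z$, for each $h$ we have $u_t(y)v_t(y+\nu h)=0$ for almost every $y$. Integrating the squared modulus in $(y,h)$ gives $\|u_t\|\,\|v_t\|=0$, a contradiction.
\end{proof}

\subsection{Small $\hbar$}

We use the following standard facts, in which the constants do not depend on $\hbar\le1$.
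\begin{itemize}
\item[(F1)] There is $n=n(d)$ such that $\|\Op(\varphi)\|\le C\sum_{|\beta|\le n}\|\partial^\beta\varphi\|_{L^\infty}$ and $\|\varrho[\varphi]\|_1\le C\sum_{|\beta|\le n}\|\partial^\beta\varphi\|_{L^1}$. See \cite[Chapters 7 and 9]{DS}.
\item[(F2)] If $q$ is a product of $m$ factors among the $x_j$ and $p_j$, then $\|qu\|\le C_m\|N^{m/2}u\|$. This is seen with creation and annihilation operators.
\item[(F3)] The projection $\Pi_R=\mathbf 1_{N\le R}$ has finite rank, and its range lies in $\mS$. By Cauchy-Schwarz, $\|\rho-\Pi_R\rho\Pi_R\|_1\le2(R^{-1}\tr N\rho)^{1/2}$ for every state $\rho$.
\item[(F4)] Let $\tau_z$ be the conjugation by a Weyl operator that translates Wigner functions by $z$. The maps $\Hu:\TC\to L^1$ and $\op Q:L^1\to\TC$ are contractions that commute with translations. The function $\Hu\rho$ is the Wigner function of $\rho$ convolved with the Gaussian of covariance $\frac\hbar2I$ \cite{LP}. Consequently $\op Q\Hu\rho$ is the average of $\tau_z\rho$ over a centred Gaussian $z$ of covariance $\hbar I$.
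\end{itemize}
We also need the consistency of \eqref{wfp} with \eqref{kfp}:
\begin{equation}\label{consist}
\op L_\hbar\varrho[f]=\varrho[\op L_0f+\hbar^2\op R_\hbar f],\qquad\text{with }\op R_\hbar,\ \op R_\hbar^*\text{ equicontinuous on }\mS(\RR^{2d}).
\end{equation}
For the diffusion terms this is \textbf{(H4)}. For the potential, Taylor's formula and \textbf{(H1)} show that
$$
\hbar^{-3}\big(V(x+\tfrac{\hbar y}2)-V(x-\tfrac{\hbar y}2)-\hbar y\cdot\nabla V(x)\big)
$$
and each of its derivatives are bounded by polynomials in $(x,y)$ that do not depend on $\hbar$.

The next lemma says that solutions become regular at the classical scale, whatever the initial state.

\begin{lemma}\label{reg}
There is a uniform $\hbar_0>0$ such that, for all $E,t_0>0$,
$$
\lim_{z\to0}\ \sup\ \|\tau_zS_t\rho-S_t\rho\|_1=0 .
$$
The supremum is taken over all parameters satisfying \textbf{(H4)} with $\hbar\le\hbar_0$, all $t\ge t_0$, and all states $\rho$ of energy at most $E$.
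\end{lemma}

\begin{proof}
We compare $S_t$ with a Gaussian evolution during a last short time interval, as Fournier and Printems \cite{FP} did for stochastic differential equations.

\step1{The evolution without potential}
For $V=0$, the solution of \eqref{wfp} at time $s$ is obtained by pushing $f$ forward by $M_s$ and convolving with the centred Gaussian $g_s$ of covariance $\Sigma_s$. On each pair $(x_j,\xi_j)$ these matrices are
$$
M_s=\begin{pmatrix}1&c_s\\0&e^{-\gamma s}\end{pmatrix},\qquad
\Sigma_s=2\int_0^sM_r\mathbb DM_r^{\mathsf T}\rd r,\qquad
\mathbb D=\begin{pmatrix}D_{qq}&D_{pq}\\D_{pq}&D_{pp}\end{pmatrix},
$$
where $c_s=(1-e^{-\gamma s})/\gamma$. Let $S_s^0$ be the corresponding map on $\mC$.

By \textbf{(H4)}, $D_{qq}\ge c\hbar^2$, so $D_{pq}^2/D_{qq}=O(\hbar^2)$. Hence $\mathbb D\ge\operatorname{diag}(0,\gamma T/2)$ for $\hbar\le\hbar_0$, and
$k\cdot\Sigma_sk\ge\gamma T\int_0^s\big(k_2+c_r(k_1-\gamma k_2)\big)^2\rd r$ for $k\in\RR^2$. This gives
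\begin{equation}\label{cov}
c\operatorname{diag}(s^3,s)\le\Sigma_s\le CI\qquad(0<s\le1).
\end{equation}
Put $\eta=e^{-\gamma s}$. Since $\sqrt{\det}$ is superadditive on non-negative $2\times2$ matrices,
$$
\sqrt{\det\Sigma_s}\ge2\sqrt{\det\mathbb D}\int_0^se^{-\gamma r}\rd r\ge\tfrac\hbar2(1-\eta).
$$
The Gaussian of covariance $\Sigma_s/(1-\eta)$ thus satisfies the uncertainty relation. It is therefore the Wigner function of a state $\sigma_s\in\mC$.

\step2{Smoothing in trace norm}
For $e\in\RR^{2d}$, let $\partial_e$ act on operators by differentiating their Wigner function in the direction $e$. We claim that, for non-negative $\rho\in\mC$, $s\le1$ and every integer $m\ge0$,
\begin{equation}\label{smooth}
\|\jp x^m(\partial_eS_s^0\rho)\jp x^m\|_1\le C_m\,(e\cdot\Sigma_s^{-1}e)^{1/2}\,\tr\big(\jp{x+c_sp}^{2m}\rho\big).
\end{equation}
We use the beam splitter representation of Gaussian channels, see \cite{KS}. Let $Z=(x,p)$, and define on $\mathfrak h\otimes\mathfrak h$
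$$
Z'=M_sZ\otimes1+\sqrt{1-\eta}\;1\otimes Z .
$$
As $\det M_s=\eta$, the operators $Z'$ satisfy the same Weyl relations as $Z$. By the Stone-von Neumann theorem there are a Hilbert space $\mathfrak k$ and a unitary $U:\mathfrak h\otimes\mathfrak h\to\mathfrak h\otimes\mathfrak k$ with $UZ'U^*=Z\otimes1$. The map $\Phi=\tr_{\mathfrak k}(U\cdot U^*)$ is a contraction for the trace norm.

Testing against $e^{ik\cdot Z}$ identifies the Wigner function of $\Phi(\rho\otimes\sigma)$. It is the convolution of those of $\rho$ and $\sigma$, pushed forward by $M_s$ and by $\sqrt{1-\eta}$ respectively. Let $\ell=\sqrt{1-\eta}\;e\cdot\Sigma_s^{-1}Z$. The operator $\frac12(\ell\sigma+\sigma\ell)$ has the Wigner function of $\sigma$ multiplied by the symbol of $\ell$, and $\partial_eg_s(z)=-(e\cdot\Sigma_s^{-1}z)g_s(z)$. Therefore
$$
S_s^0\rho=\Phi(\rho\otimes\sigma_s),\qquad\partial_eS_s^0\rho=-\tfrac12\Phi\big(\rho\otimes(\ell\sigma_s+\sigma_s\ell)\big),\qquad\tr\ell^2\sigma_s=e\cdot\Sigma_s^{-1}e .
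$$
Let $X'$ be the position part of $Z'$. The left-hand side of \eqref{smooth} is at most
$$
\|\jp{X'}^m(\rho^{1/2}\otimes\ell\sigma_s^{1/2})\|_2\;\|\jp{X'}^m(\rho^{1/2}\otimes\sigma_s^{1/2})\|_2 .
$$
With $n=\sqrt{1-\eta}\,x$, we have $\jp{X'}^{2m}\le2^m\jp{x+c_sp}^{2m}\otimes\jp n^{2m}$, since all the operators involved commute. By \eqref{cov}, $\tr n_j^2\sigma_s\le C$. Wick's formula for the Gaussian state $\sigma_s$, with Cauchy-Schwarz applied to each two-point function, gives
$$
\tr\jp n^{2m}\sigma_s\le C_m,\qquad\tr\big(\ell\jp n^{2m}\ell\,\sigma_s\big)\le C_m\tr\ell^2\sigma_s .
$$
This proves \eqref{smooth}.

\step3{The potential as a perturbation}
For $\omega\in\mC$, the kernel of $\partial_{\xi_j}\omega$ is $-\frac i\hbar(x_j-y_j)\omega(x,y)$. So the kernel of $-\frac i\hbar[V,\omega]$ is
$$
\sum_jF_j(x,y)\,(\partial_{\xi_j}\omega)(x,y),\qquad F_j(x,y)=\int_0^1\partial_jV(y+r(x-y))\,\rd r .
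$$
By \textbf{(H1)} we can fix $m$ so large that $F_j\jp x^{-m}\jp y^{-m}$ has an integrable Fourier transform. Multiplying a kernel by $e^{ik\cdot x}e^{ik'\cdot y}$ preserves the trace norm. Hence
$$
\hbar^{-1}\|[V,\omega]\|_1\le C\sum_j\|\jp x^m(\partial_{\xi_j}\omega)\jp x^m\|_1 .
$$
Let $\rho$ be non-negative, with $\tr\rho\le1$ and $\rho=\Pi_R\rho\Pi_R$. By \eqref{cov}, \eqref{smooth} and (F2), $\hbar^{-1}\|[V,S_r^0\rho]\|_1\le CR^mr^{-1/2}$. Duhamel's formula $S_s\rho-S_s^0\rho=-\frac i\hbar\int_0^sS_{s-r}[V,S_r^0\rho]\,\rd r$ then gives
\begin{equation}\label{onestep}
\|S_s\rho-S_s^0\rho\|_1\le CR^m\sqrt s\qquad(0<s\le1).
\end{equation}

\step4{Putting the three steps together}
Let $s\le\min(t_0,1)$ and $\rho'=\Pi_R(S_{t-s}\rho)\Pi_R$. By \eqref{drift}, (F3) and \eqref{onestep},
$$
\|S_t\rho-S_s^0\rho'\|_1\le C\big((1+E)/R\big)^{1/2}+CR^m\sqrt s .
$$
By \eqref{cov} and \eqref{smooth} with exponent $0$, $\|\tau_zS_s^0\rho'-S_s^0\rho'\|_1\le C|z|s^{-3/2}$. Now choose $R$ large, then $s$ small, then $z$ small.
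\end{proof}

The Husimi functions $\Hu S_t\rho$ of the solutions in Lemma~\ref{reg} have bounded second moments, and by (F4) they are equicontinuous in $L^1$ under translations. By the Riesz-Fr\'echet-Kolmogorov theorem,
\begin{equation}\label{compact}
\text{these functions }\Hu S_t\rho\text{ form a relatively compact subset of }L^1(\RR^{2d}).
\end{equation}

Recall that $P_t$ is the semigroup of the Langevin process
$$
\rd X=\Xi\,\rd t,\qquad\rd\Xi=-(\nabla V(X)+\gamma\Xi)\,\rd t+\sqrt{2\gamma T}\,\rd\mathcal B ,
$$
where $\mathcal B$ is a Brownian motion. The drift is locally Lipschitz, and $\op L_0^*w\le-aw+b$ by the computation of Proposition~\ref{weight} (enlarge $b$ if necessary). So the process is unique and does not explode. By Girsanov's theorem, applied up to the exit times from large balls, its law on $[0,t]$ is equivalent to the law of the Gaussian process with $V=0$. In particular, for every probability measure $\mu$,
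\begin{equation}\label{pos}
P_t\mu\text{ has an almost everywhere positive density when }t>0 .
\end{equation}

\begin{lemma}\label{finite}
Let $\hbar_n\to0$, with coefficients satisfying \textbf{(H4)}, and denote the semigroups by $S^n_t$. Let $\rho_n$ be states of bounded energy with $\Hu\rho_n\to\mu$ weakly, and let $t_n\to t\in(0,\infty)$. Then
$$
\|\Hu S^n_{t_n}\rho_n-P_t\mu\|_{L^1}\to0,\qquad\|S^n_{t_n}\rho_n-\op QP_t\mu\|_1\to0 .
$$
\end{lemma}

\begin{proof}
The probability densities $f_n(s)=\Hu S_s^n\rho_n$ have bounded second moments. For $\varphi\in\mS$, (F1) and (F4) give $\int\varphi f_n(s)=\tr(\Op(\varphi)S^n_s\rho_n)+O(\hbar_n)$. Together with Theorem~\ref{semigroup}(a) and \eqref{consist}, this yields
$$
\int\varphi f_n(s)-\int\varphi f_n(0)=\int_0^s\!\!\int(\op L_0^*\varphi)f_n(r)\,\rd r+O\big((1+s)\hbar_n\big).
$$
By the Arzel\`a-Ascoli theorem, a subsequence converges weakly, locally uniformly in $s$, to a weakly continuous curve of probability measures $\mu_s$. This curve solves \eqref{kfp} in the sense of distributions, and $\mu_0=\mu$.

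The $x$-marginal of $\mu_s$ is also the weak limit of the position densities of $S^n_s\rho_n$. So $\int V\rd\mu_s$ is bounded. By \textbf{(H3)}, the coefficients of $\op L_0^*$ are integrable for $\mu_s\,\rd s$ on bounded time intervals. Under this condition, the superposition principle \cite[Theorem 2.5]{Trevisan} states that the $\mu_s$ are the marginals of a solution of the martingale problem for $\op L_0^*$. Hence $\mu_s=P_s\mu$, and the whole sequence converges.

By \eqref{compact}, the weak convergence $f_n(t_n)\to P_t\mu$ holds in $L^1$. Finally, $\|S^n_{t_n}\rho_n-\op Qf_n(t_n)\|_1\to0$ by (F4) and Lemma~\ref{reg}, and $\op Q$ is a contraction.
\end{proof}

\subsection{Proof of Proposition \ref{overlap}}

Suppose that the statement fails. Then there are parameters satisfying \textbf{(H4)}, and states $\rho_n,\sigma_n$ of energy at most $E$, such that $\|S_1^n\rho_n-S_1^n\sigma_n\|_1\to2$. We may assume that the parameters converge.

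If $\hbar_n\to\hbar>0$, the limiting parameters satisfy \textbf{(H4)}. The operators $N$ for the values $\hbar_n$ and $\hbar$ are uniformly comparable as forms. So by (F3) the states lie in a compact subset of $\TC$, and along a subsequence $\rho_n\to\rho$ and $\sigma_n\to\sigma$. Theorem~\ref{semigroup}(b) gives $\|S_1\rho-S_1\sigma\|_1=2$, which contradicts Lemma~\ref{fixed}.

If $\hbar_n\to0$, then along a subsequence $\Hu\rho_n\to\mu$ and $\Hu\sigma_n\to\mu'$ weakly, for some probability measures $\mu,\mu'$. By Lemma~\ref{finite} and \eqref{pos},
$$
\limsup_n\|S_1^n\rho_n-S_1^n\sigma_n\|_1\le\|P_1\mu-P_1\mu'\|_{L^1}<2 ,
$$
which is again a contradiction. \qed

\section{The steady state and its classical limit}\label{sec:steady}

\subsection{Proof of Theorem \ref{main}}

The states of finite energy form a closed subset of the Banach space $(\mX,\op G)$, which is invariant under $S_t$ by \eqref{drift}. By Proposition~\ref{contr}, $S_1$ is a strict contraction of this set, so it has a unique fixed point $\rho_\infty$ there. For every $t$, the state $S_t\rho_\infty$ is also a fixed point of $S_1$, and therefore equals $\rho_\infty$. Letting $t\to\infty$ in \eqref{drift} gives $\tr W\rho_\infty\le b/a$.

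By \eqref{drift} and \eqref{minform}, $\op G[S_r\omega]\le(1+b/a)\op G[\omega]$ for all $r\ge0$. If $\tr\omega=0$, we obtain
$$
\op G[S_t\omega]\le(1+b/a)\,\theta^{\lfloor t\rfloor}\,\op G[\omega].
$$
Apply this to $\omega-(\tr\omega)\rho_\infty$ and use \eqref{equiv}. This proves \eqref{decay} with $\lambda=-\log\theta$, and all constants are uniform.

States of finite energy are dense among all states, and $S_t$ contracts the trace norm. So $S_t\rho\to\rho_\infty$ for every state $\rho$. In particular, there is no other stationary state. \qed

\subsection{Proof of Theorem \ref{classical}}

\step1{Bounds on the classical solution}
We first show that $f(t)=P_t\fin$ is bounded in $\mS$ for $t\ge0$. Since $|\nabla_\xi w|^2\le Cw$, we have $\op L_0^*w^j\le-\frac a2w^j+C_j$ for all integers $j\ge1$. So every moment of $f(t)$ is bounded in time. Let $\mathcal Y^q$ be the Fr\'echet space of distributions $g$ such that $\jp z^mg\in H^q(\RR^{2d})$ for all $m$. The moment bounds imply that $f$ is bounded in $\mathcal Y^{-d-1}$.

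Let $P_s^0$ be the semigroup of \eqref{kfp} for $V=0$. It is described by $M_s$ and $\Sigma_s$ with $\mathbb D=\operatorname{diag}(0,\gamma T)$, and \eqref{cov} holds for it. With $s=\min(t,1)$,
$$
f(t)=P_s^0f(t-s)+\int_0^sP_r^0\dv_\xi\big(\nabla V\,f(t-r)\big)\,\rd r .
$$
The first term is bounded in $\mS$. For $t\le1$ this is because $\fin\in\mS$, and for $t\ge1$ it follows from the moment bounds.

In Fourier variables $k=(k_x,k_\xi)$, the operator $P_r^0\nabla_\xi$ is the change of variables $k\mapsto M_r^{\mathsf T}k$ followed by multiplication by $i(c_rk_x+e^{-\gamma r}k_\xi)e^{-k\cdot\Sigma_rk/2}$. By \eqref{cov}, this multiplier and each of its derivatives are bounded by
$$
Cr^{-1/2}e^{-cr^3|k|^2}\le Cr^{-7/8}\jp k^{-1/4}.
$$
The factor $r^{-7/8}$ is integrable, and multiplication by $\nabla V$ is continuous on $\mathcal Y^q$ by \textbf{(H1)}. So a bound on $f$ in $\mathcal Y^q$ implies a bound in $\mathcal Y^{q+1/4}$. By induction, $f$ is bounded in $\mS$. The equation then shows that $f\in C^1([0,\infty);\mS)$.

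\step2{Proof of (i)}
By \textbf{(H1)} and (F2), $W^{1/2}N^{-m}$ is uniformly bounded for some integer $m$. The Wigner function of $N^m\varrho[g]N^m$ is obtained from $g$ by a differential operator whose coefficients are polynomials in $(z,\hbar)$. By (F1), $\|\varrho[g]\|_W$ is thus bounded by a Schwartz seminorm of $g$, uniformly in $\hbar$.

By \eqref{consist} and Step 1, the residual
$$
r(t):=\op L_\hbar\varrho[f(t)]-\partial_t\varrho[f(t)]=\hbar^2\varrho[\op R_\hbar f(t)]
$$
satisfies $\|r(t)\|_W\le C'\hbar^2$. It has trace zero, as does $\rin-\varrho[\fin]$. It remains to apply \eqref{decay} to each term of
$$
S_t\rin-\varrho[f(t)]=S_t\big(\rin-\varrho[\fin]\big)+\int_0^tS_{t-s}\,r(s)\,\rd s .
$$

\step3{Proof of (ii)}
The density $f_\infty$ belongs to $\mS$ by \textbf{(H1-2)}. For the upper bound, take $\rin=\rho_\infty$ and $\fin=f_\infty$ in (i), and let $t\to\infty$.

For the lower bound, let $\varphi\in C_c^\infty(\RR^d)$ be real. Then $\op L_\hbar^*\varphi=\frac12(\nabla\varphi\cdot p+p\cdot\nabla\varphi)+D_{qq}\Delta\varphi$, and this observable has zero mean in the state $\rho_\infty$ by Theorem~\ref{semigroup}(a). Choose $\varphi=\frac12|x|^2\chi_0(x/R)$ and let $R\to\infty$. Since $\rho_\infty$ has finite energy, dominated convergence gives
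\begin{equation}\label{virial}
\tr Y\rho_\infty=-d\,D_{qq},\qquad Y:=\tfrac12(x\cdot p+p\cdot x).
\end{equation}
On the other hand, $\tr Y\varrho[f_\infty]=\int x\cdot\xi\,f_\infty=0$, and $\pm Y\le CW$. Hence $\|\rho_\infty-\varrho[f_\infty]\|_W\ge cD_{qq}\ge c'\hbar^2$.

\step4{Proof of (iii)}
It suffices to treat sequences $\hbar_n\to0$ and $t_n\to t\in[t_0,\infty]$. Write $\rho_n=\rin^{\hbar_n}$.

By Lemma~\ref{finite} and \eqref{compact}, the weakly continuous curve $(P_s\mu)_{s\ge t_0}$ lies in a compact subset of $L^1$. It is therefore continuous in $L^1$. If $t<\infty$, the claim now follows from Lemma~\ref{finite}.

Let $t=\infty$. By \eqref{decay}, $\|S^n_{s'}\rho_n-S^n_s\rho_n\|_1\le Ce^{-\lambda s}$ for $s'\ge s>0$, where $C$ depends on the energy bound. Taking Husimi functions and letting $n\to\infty$ gives $\|P_{s'}\mu-P_s\mu\|_{L^1}\le Ce^{-\lambda s}$. Using Lemma~\ref{finite} at the fixed time $s$, we obtain
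$$
\limsup_n\|S^n_{t_n}\rho_n-\op QP_{t_n}\mu\|_1\le2Ce^{-\lambda s}.
$$
Since $s$ is arbitrary, the proof is complete. \qed

\section{Concluding remarks}

The trace norm controls the $L^2$ and $L^\infty$ norms of the Wigner function, up to a power of $\hbar$. For fixed $\hbar$, Theorem~\ref{main} therefore gives exponential convergence for \eqref{wfp} in these norms as well. The identity \eqref{virial} shows that $\rho_\infty$ is never a function of $H$: such an operator has a real kernel, and then $Y$ has mean zero. In particular $\rho_\infty$ is not a Gibbs state at any temperature, which explains why an argument that does not use the steady state is needed.

Unlike the rate in \cite{BHM}, our rate $\lambda$ is not explicit, because Proposition~\ref{overlap} is proved by compactness. We have also not tracked its dependence on $\gamma$ and $T$, which would be needed to study weak noise or tunnelling between wells. Potentials that grow more slowly than $|x|^2$, singular potentials and the self-consistent Wigner-Poisson coupling are not covered. For slowly growing potentials, the classical theory suggests that $W$ should be replaced by an exponential weight.

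\end{document}
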